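\documentclass[12pt]{article}

\usepackage{amssymb,amsmath,amsthm,enumerate}

\newcommand{\vp}{\varepsilon}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cl}[1]{{\mathcal{#1}}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\vnotimes}{\mathbin{\overline{\otimes}}}
\newcommand{\IIi}{$\mathrm{II}_1$ }

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{exm}[lem]{Example}

\begin{document}

\title{\textsc{Ultrasingular Masas in the Hyperfinite Factor and in Tensor Products}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A masa $A$ in a \IIi factor $M$ is called ultrasingular if every automorphism of $M$ preserving $A$ is implemented by a unitary of $A$. We show that the hyperfinite \IIi factor contains such masas, and that so does the tensor product of any two separable \IIi factors. Given an irreducible hyperfinite subfactor $B$ of an arbitrary separable \IIi factor $M$, we find a masa $A\subseteq B$ whose symmetries in $M$ are, modulo the unitaries of $A$, exactly the automorphisms fixing $B$ pointwise. The basic example is a corner of the crossed product by Chacon's transformation. The method also proves the conjecture of Neshveyev and St\o rmer for the generic measure preserving transformation.
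\end{abstract}

\section{Introduction}\label{sec1}

This paper is concerned with the symmetries of a maximal abelian subalgebra (masa) $A$ in a \IIi factor $M$. Dixmier \cite{Dixmier} measured these by the unitaries $u\in M$ with $uAu^*=A$, and called $A$ \emph{singular} when all such unitaries lie in $A$. He gave examples in the hyperfinite factor $R$, and Popa \cite{Popa.Singular} showed that every separable \IIi factor has a singular masa. At the other extreme are the Cartan masas, whose normalizing unitaries generate the factor and encode a measured equivalence relation \cite{FM}.

The behavior of these inner symmetries under tensor products is well understood. Tensor products of singular masas are singular \cite{SSWW}, the algebra generated by the normalizers of a tensor product of masas factorizes \cite{Chifan}, and Fang, Smith, White and Wiggins \cite{FSWW} proved the corresponding formula for the groupoid normalizers of inclusions $B\subseteq M$ with $B'\cap M\subseteq B$. Here we take up the problem of controlling all the symmetries of a masa, whether or not they are implemented in $M$. For a von Neumann subalgebra $B\subseteq M$, write
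\[
\Aut(M,B)=\{\theta\in\Aut(M):\theta(B)=B\},\quad
\Aut(M|B)=\{\theta\in\Aut(M):\theta|_B=\id\}.
\]

\begin{defn}
A masa $A\subseteq M$ is \emph{ultrasingular} if $\Aut(M,A)=\{\Ad w:w\in\cl U(A)\}$.
\end{defn}

This notion goes back to Popa \cite{Popa.Singular}, who obtained examples in factors with property (T). There only countably many outer automorphism classes have to be eliminated, so they can be treated one at a time. That approach is not available for $R$, and we know of no earlier example in this factor. The usual sources of singular masas in $R$ fail for the following reasons.

\begin{exm}\label{exm1}
(i) If $A$ contains a nontrivial central sequence of $M$, then the continuous injection $\cl U(A)/S^1\to\Aut(M|A)$ of Polish groups is not a homeomorphism, so it is not onto. Thus an infinite tensor product of masas is never ultrasingular. Nor is a tensor square, because of the flip.

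(ii) Let $T$ be a weakly mixing transformation of a probability space $X$. The implementing unitary $u$ generates a singular masa $N_T$ in $R_T=L^\infty(X)\rtimes_T\Z\cong R$ (see \cite{NS}). This masa is preserved by the dual action, which multiplies $u$ by scalars.
\end{exm}

Our main theorem produces ultrasingular masas in $R$ and in all tensor products. It also strengthens the existence theorem for singular masas in every separable \IIi factor.

\begin{thm}\label{Main}
Let $M$ be a \IIi factor with separable predual.
\begin{enumerate}[\rm(i)]
\item Every irreducible hyperfinite subfactor $B\subseteq M$ contains a singular masa $A$ of $M$ such that
\[
\Aut(M,A)=\{\Ad w:w\in\cl U(A)\}\times\Aut(M|B).
\]
In particular, $M$ has a masa which is fixed pointwise by every automorphism preserving it.
\item If $M=R$, or more generally if $M=M_1\vnotimes M_2$ for any \IIi factors $M_1,M_2$, then $M$ contains a continuum of ultrasingular masas, no two of which are conjugate by an automorphism.
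\end{enumerate}
\end{thm}

Part (i) is Corollary \ref{cor5.3}, and part (ii) is proved in Theorems \ref{thm4.5} and \ref{thm6.3}. We do not decide whether every separable \IIi factor has an ultrasingular masa. For instance, we obtain only part (i) for the free group factors.

The masas of Example \ref{exm1} (ii) were studied by Neshveyev and St\o rmer \cite{NS}, who conjectured that the inclusion $N_T\subseteq R_T$ determines a weakly mixing action of an abelian group up to conjugacy. They proved this under the extra assumption that the two Cartan masas are inner conjugate. Popa \cite[Theorem 0.7]{Popa.Rigidity} proved it for clustering actions, such as Bernoulli shifts. Clustering transformations are mixing, so they form a meager set. Our argument applies to a residual set.

\begin{thm}\label{Generic}
There is a dense $G_\delta$ set of measure preserving transformations $T$ with the following property. If $S$ is a free ergodic probability measure preserving action of a countable abelian group $G$, and $N_S\subseteq R_S$ is isomorphic to $N_T\subseteq R_T$, then $S$ is conjugate to $T$ under an isomorphism $G\cong\Z$.
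\end{thm}

We now outline the proofs and indicate where the ideas come from. The bimodule $L^2(R_T)$ over $N_T\cong L^\infty(\T)$ defines a measured graph on the circle, in which $z$ is joined to $z+t$ for $t$ in the spectrum of $T$. This is the invariant used in \cite{NS,DSS}. For Chacon's transformation, a sum $s+t$ of two spectral values determines the pair $\{s,t\}$. We derive this from a weak limit of powers of $T$, a device taken from the work of Ageev \cite{Ageev} and Ryzhikov \cite{Ryzhikov} on homogeneous spectrum. It follows that the graph remembers the parallelograms of the circle, and in Section \ref{sec3} we deduce that symmetries act by rotations or reflections. These are removed by cutting down by an asymmetric subset of the circle. Section \ref{sec4} deals with the automorphisms which fix the resulting masa pointwise. Such an automorphism is a multiplier on the edges of the graph, and a spectral gap allows us to untwist it into an element of the centralizer of $T$.

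In Section \ref{sec5} we place this masa inside a given hyperfinite subalgebra $B\subseteq M$ so that $L^2(B)$ is exactly the singular part of the bimodule $L^2(M)$. The masa then determines $B$. The random perturbation used for this is a two-variable relative of the cocycles with Lebesgue spectrum of Helson and Parry \cite{HP}. Absolutely continuous complements were constructed by other means in \cite{Popa.Coarse}, and the singular part of a bimodule plays a central role in \cite{Hayes}. Section \ref{sec6} shows that three hyperfinite subfactors suffice to detect the outer automorphisms of a tensor product. Theorem \ref{Generic} is proved in Section \ref{sec7}.

\section{Notation and preliminaries}\label{sec2}

All von Neumann algebras have separable preduals, all measure spaces are standard, and $\tau$ denotes the normalized trace. A subfactor $B\subseteq M$ is irreducible if $B'\cap M=\mathbb C1$. We write $\T=\mathbb R/\Z$ additively, with Haar measure $m$, and put $e(t)=e^{2\pi it}\in S^1$. For a free ergodic probability measure preserving action $S$ of a countably infinite abelian group $G$ on $Y$, we set $R_S=L^\infty(Y)\rtimes G$ and $N_S=L(G)$.

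Let $A=L^\infty(Z,\mu)$ be a subalgebra of $M$, with $\mu$ given by the trace. The left and right actions of $A$ on $L^2(M)$ define a projection valued measure $P$ on $Z\times Z$. Each vector $\xi$ has a \emph{left-right measure} $\mu_\xi=\langle P(\cdot)\xi,\xi\rangle$, whose marginals are absolutely continuous with respect to $\mu$. We call $\xi$ \emph{singular} or \emph{absolutely continuous} over $A$ if $\mu_\xi$ has that property with respect to $\mu\times\mu$. The background results we need are the following.

\begin{pro}\label{Facts}
Let $M$ be a \IIi factor.
\begin{enumerate}[\rm(i)]
\item The singular and the absolutely continuous vectors over an abelian subalgebra $A$ form complementary orthogonal subspaces of $L^2(M)$, and these are respected by isomorphisms of inclusions. The value of $P$ on the diagonal is the projection onto $L^2(A'\cap M)$.
\item $M$ contains an irreducible hyperfinite subfactor.
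\item If $B\subseteq M$ is an irreducible hyperfinite subfactor and $T$ is an ergodic transformation of a nonatomic probability space $X$, then $B$ can be identified with $R_T$ in such a way that $L^\infty(X)$ is a masa in $M$.
\end{enumerate}
\end{pro}

Part (i) is spectral theory and part (ii) is from \cite{Popa.Kadison}. For part (iii), it is shown in \cite{Popa.Kadison} that $B$ has a Cartan masa which is maximal abelian in $M$, and any two Cartan masas of $R$ are conjugate by an automorphism \cite{CFW}.

Let $T$ be a weakly mixing transformation of a nonatomic probability space $(X,\mu)$. Its Koopman operator is $Ua=a\circ T^{-1}$, and the implementing unitary $u\in R_T$ satisfies $uau^*=Ua$. We identify $N_T$ with $L^\infty(\T)$ so that $u$ is the function $e(z)$. Let $\sigma$ be a probability measure on $\T$ of maximal spectral type for $U$ on $L^2_0(X)=L^2(X)\ominus\mathbb C1$. It is nonatomic by weak mixing, and it has full support by Rokhlin's lemma.

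The map $an\mapsto a\otimes n$, for $a\in L^\infty(X)$ and $n\in N_T$, gives
\begin{equation}\label{eq2.1}
L^2(R_T)\ominus L^2(N_T)=L^2_0(X)\otimes L^2(\T).
\end{equation}
If $t$ is the spectral variable of $U$ and $z$ is the variable of $L^2(\T)$, then $n\in N_T$ acts on the right by $n(z)$ and on the left by $n(z+t)$. So the left-right measure class of \eqref{eq2.1} is that of $\nu_\sigma$, the law of $(z,z+t)$ under $m\times\sigma$. The same description holds for $N_S\subseteq R_S$, with $\widehat G$ in place of $\T$.

We will consider weakly mixing transformations for which there are integers $n_k$ with
\begin{equation}\label{W}
U^{n_k}\to\tfrac12(1+U)\quad\text{in the weak operator topology.}
\end{equation}
Necessarily $|n_k|\to\infty$. Since $1+e(t)$ vanishes at only one point, the Riemann--Lebesgue lemma shows that $\sigma$ is then singular with respect to $m$. Hence every vector of $L^2(R_T)$ is singular over $N_T$.

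Chacon's transformation is the rank one transformation obtained by repeatedly cutting the tower into three columns and placing one spacer above the middle column.

\begin{pro}\label{Chacon}
Chacon's transformation has the following properties.
\begin{enumerate}[\rm(i)]
\item It is weakly mixing and has simple spectrum {\rm(}see \cite{Ferenczi}{\rm)}.
\item It satisfies \eqref{W} {\rm(}see \cite{JPRR}{\rm)}.
\item The only invertible measure preserving transformations commuting with it are its powers \cite{delJunco}.
\end{enumerate}
\end{pro}

We end the section with two connectivity properties of the graph defined by $\nu_\sigma$. The first holds for every weakly mixing $T$.

\begin{lem}\label{lem2.3}
Let $h$ be a bounded measurable function on $Y\subseteq\T$. If $h(z+t)=h(z)$ for $m\times\sigma$-almost all $(z,t)$ with $z,z+t\in Y$, then $h$ is essentially constant.
\end{lem}

\begin{proof}
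The function $t\mapsto\int 1_Y(z)1_Y(z+t)|h(z+t)-h(z)|\,dz$ is continuous and vanishes $\sigma$-almost everywhere. As $\sigma$ has full support, it vanishes everywhere. Integrating over $t$ with respect to $m$ gives $h(z)=h(z')$ for almost all $(z,z')\in Y^2$.
\end{proof}

\begin{lem}\label{lem2.4}
For Chacon's transformation there is a constant $\gamma\in(0,1]$ such that
\begin{equation}\label{gap}
\iint|F(z+t)-F(z)|^2\,dz\,d\sigma(t)\ge2\gamma\Big(\|F\|_2^2-\Big|\int F\Big|^2\Big),\qquad F\in L^2(\T).
\end{equation}
\end{lem}

\begin{proof}
By Proposition \ref{Chacon} (iii), the powers of $T$ form a closed subgroup of the Polish group $\Aut(X,\mu)$. Being countable, this subgroup is discrete. If $\int e(k_jt)\,d\sigma(t)\to1$, then $U^{k_j}\to1$ strongly, so $k_j=0$ eventually. Thus there is $\gamma\in(0,1]$ with $\operatorname{Re}\int e(kt)\,d\sigma(t)\le1-\gamma$ for all $k\ne0$. Expanding $F$ in its Fourier series gives \eqref{gap}.
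\end{proof}

\section{Isomorphisms between corners}\label{sec3}

In this section $T$ is any weakly mixing transformation satisfying \eqref{W}. We show that the inclusion $N_T\subseteq R_T$, and each of its large corners, remembers the affine structure of the circle.

\begin{lem}\label{lem3.1}
There is a $\sigma\times\sigma$-conull Borel set $\Omega\subseteq\T^2$ such that, whenever $(s,t),(s',t')\in\Omega$ satisfy $s+t=s'+t'$, we have $\{s,t\}=\{s',t'\}$.
\end{lem}

\begin{proof}
By \eqref{W}, $e(n_kt)\to(1+e(t))/2$ weakly in $L^2(\sigma)$. Hence
\[
e(n_k(s+t))\to\tfrac14\big(1+e(s)+e(t)+e(s+t)\big)
\]
weakly in $L^2(\sigma\times\sigma)$. The functions of $s+t$ form a closed subspace, so there is a Borel function $g$ with $e(s)+e(t)=g(s+t)$ on a conull set $\Omega$. On this set, $e(s)$ and $e(t)$ are the two roots of $\zeta^2-g(s+t)\zeta+e(s+t)$.
\end{proof}

\begin{lem}\label{lem3.2}
Let $K$ be a compact metrizable abelian group, let $E\subseteq\T$ be a Borel set with $m(E)>2/3$, and let $f\colon E\to K$ be a Borel map. Suppose that
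\begin{equation}\label{par}
f(z+s)+f(z+t)=f(z)+f(z+s+t)
\end{equation}
for $m\times\sigma\times\sigma$-almost all $(z,s,t)$ for which the four arguments lie in $E$. Then $f=\phi+k$ almost everywhere, where $\phi\colon\T\to K$ is a continuous homomorphism and $k\in K$.
\end{lem}

\begin{proof}
Compose $f$ with each of the countably many characters of $K$. The continuity argument of Lemma \ref{lem2.3}, applied in the variables $(s,t)$, shows that for \emph{every} $(s,t)$ the equation \eqref{par} holds for almost all $z$ for which it is defined. Fix $t$ and integrate over $s$. It follows that $f(z+t)-f(z)$ is almost everywhere equal to a constant $\phi(t)$ on $E\cap(E-t)$. The map $\phi$ is measurable, and it is additive because any three translates of $E$ meet in a set of positive measure. So $\phi$ is a continuous homomorphism. Finally, $f-\phi$ takes equal values at almost every pair of points of $E$.
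\end{proof}

Let $\rho$ be a probability measure on a compact metrizable abelian group $K$. We call a triple $(z_0,z_1,z_2)\in K^3$ a \emph{path} with endpoints $z_0,z_2$, and we call $(z_0,z_0-z_1+z_2,z_2)$ its \emph{flip}. Let $\pi_\rho$ be the law of $(z,z+t,z+t+s)$, where $z$ has Haar distribution, $s$ and $t$ have law $\rho$, and the three are independent. This measure is invariant under the flip. If $\rho$ is nonatomic, then almost no path equals its flip. Lemma \ref{lem3.1} gives a $\pi_\sigma$-conull set of paths in $\T$, which we call \emph{good}, such that two distinct good paths with the same endpoints are flips of each other.

Suppose that $E\subseteq\T$, $E'\subseteq K$, and $f\colon E\to E'$ is a Borel isomorphism which preserves Haar null sets in both directions. Suppose also that $f\times f$ carries the class of $\nu_\sigma|_{E^2}$ to that of $\nu_\rho|_{E'^2}$. By uniqueness of disintegration, for almost all $z\in E$ the map $f$ carries the class of the translate $(z+\sigma)|_E$ to that of $(f(z)+\rho)|_{E'}$. Both marginals of $\nu_\sigma$ equal $m$, so Fubini's theorem gives
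\begin{equation}\label{paths}
(f\times f\times f)_*\big(\pi_\sigma|_{E^3}\big)\sim\pi_\rho|_{E'^3}.
\end{equation}

\begin{pro}\label{pro3.3}
Let $p=1_E$ and $p'=1_{E'}$ be projections in $N_T$ with $m(E)>2/3$, and let $\theta\colon pR_Tp\to p'R_Tp'$ be an isomorphism with $\theta(N_Tp)=N_Tp'$. Then there is a map $f(z)=\pm z+k$ such that $f(E)=E'$ modulo null sets and $\theta(n)=n\circ f^{-1}$ for $n\in N_Tp$.
\end{pro}

\begin{proof}
Write $\theta(n)=n\circ f^{-1}$ for a Borel isomorphism $f\colon E\to E'$. Since $\theta$ preserves the normalized traces, it induces an isomorphism between the corresponding corners of the bimodule \eqref{eq2.1}. Hence \eqref{paths} holds with $\rho=\sigma$.

Consider $(z,s,t)$ with $z,z+s,z+t,z+s+t\in E$. For almost all such triples, the paths $(z,z+t,z+s+t)$ and $(z,z+s,z+s+t)$ are distinct and their images under $f$ are good. These images are distinct and have the same endpoints, so they are flips of each other. This is \eqref{par}. By Lemma \ref{lem3.2}, $f(z)=lz+k$ almost everywhere for some $l\in\Z$. As $f$ is injective and $m(E)>1/2$, we have $l=\pm1$.
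\end{proof}

\section{Ultrasingular masas in the hyperfinite factor}\label{sec4}

Now let $T$ be Chacon's transformation, and write $N=N_T$. Call an open set $E\subseteq\T$ \emph{admissible} if its complement is a union of two disjoint closed arcs, the four arcs into which $\T$ is thereby divided have distinct positive lengths, and
\[
\vp:=1-m(E)<\gamma/20.
\]
An isometry of $\T$ which preserves $E$ modulo null sets must preserve each of the four arcs, so it is the identity.

Fix an admissible set $E$, put $p=1_E$, and fix $\theta\in\Aut(pR_Tp,Np)$. By Proposition \ref{pro3.3}, $\theta$ is the identity on $Np$. Our aim is to show that $\theta$ is implemented by a unitary of $Np$.

As $T$ has simple spectrum, the space \eqref{eq2.1} is $L^2(\T^2,m\times\sigma)$. For $x\in R_T$ with $\mathbb E_N(x)=0$, we write $\hat x(z,t)$ for the corresponding function. The left and right actions of $N$ generate all the multiplication operators on this space, and $\theta$ commutes with both actions. So there is a function $\omega$ with $|\omega(z,t)|=1_E(z)1_E(z+t)$ such that
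\begin{equation}\label{mult}
\widehat{\theta(x)}=\omega\,\hat x,\qquad x\in pR_Tp,\quad\mathbb E_N(x)=0.
\end{equation}
For $w\in\cl U(Np)$, the multiplier of $\Ad w$ is $w(z+t)\overline{w(z)}$.

The first lemma expresses the commutativity of $L^\infty(X)$ in a form which refers only to $u$. For $x_1,x_2\in R_T$ orthogonal to $N$, put
\[
(x_1*x_2)(z,s,t)=\hat x_1(z+t,s)\,\hat x_2(z,t).
\]
We have $\int|\hat x(z,t)|^2d\sigma(t)=\mathbb E_N(x^*x)(z)$ and $\int|\hat x(z-t,t)|^2d\sigma(t)=\mathbb E_N(xx^*)(z)$. Hence, in $L^2(m\times\sigma\times\sigma)$,
\begin{equation}\label{star}
\|x_1*x_2\|_2\le\min\big(\|x_1\|\,\|x_2\|_2,\ \|x_1\|_2\,\|x_2\|\big).
\end{equation}
Let $\Sigma$ be the unitary on this space which interchanges $s$ and $t$.

\begin{lem}\label{lem4.1}
If $x_1,x_2,y_1,y_2\in R_T$ are orthogonal to $N$, then
\begin{equation}\label{limit}
\lim_{L\to\infty}\frac1L\sum_{n=1}^L\big\langle x_1u^nx_2u^{-n},\,u^ny_1u^{-n}y_2\big\rangle=\big\langle x_1*x_2,\,\Sigma(y_1*y_2)\big\rangle.
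\end{equation}
\end{lem}

\begin{proof}
The terms on the left are $\|\cdot\|_2$-continuous in each of the four variables separately, uniformly in $n$. The right side is separately continuous by \eqref{star}. We may therefore take $x_1=a_1u^i$, $x_2=a_2u^j$, $y_1=b_1u^k$ and $y_2=b_2u^l$, with coefficients in $L^\infty(X)$ of mean zero. Both sides vanish unless $i+j=k+l$. In that case the $n$th term on the left is
\[
\int_X\big(a_1\overline{U^kb_2}\big)\cdot U^n\big((U^ia_2)\overline{b_1}\big)\,d\mu,
\]
and the mean ergodic theorem gives the limit $\langle a_1,U^kb_2\rangle\langle U^ia_2,b_1\rangle$. The right side is
\[
\int\hat a_1(s)\overline{e(ks)\hat b_2(s)}\,d\sigma(s)\int e(it)\hat a_2(t)\overline{\hat b_1(t)}\,d\sigma(t),
\]
which is the same number.
\end{proof}

\begin{lem}\label{lem4.2}
For $m\times\sigma\times\sigma$-almost all $(z,s,t)$ with $z,z+s,z+t,z+s+t\in E$,
\begin{equation}\label{square}
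\omega(z+t,s)\,\omega(z,t)=\omega(z+s,t)\,\omega(z,s).
\end{equation}
\end{lem}

\begin{proof}
Put $\omega_2(z,s,t)=\omega(z+t,s)\omega(z,t)$ and $W=\{(z,s,t):z,z+t,z+s+t\in E\}$. For $x_1,x_2\in pR_Tp$ orthogonal to $N$, we have $\theta(x_1)*\theta(x_2)=\omega_2\cdot(x_1*x_2)$. The functions $x_1*x_2$ span a dense subspace of $L^2(W)$, since $(pa_1p)*(pa_2u^jp)=1_W\,\hat a_1(s)\hat a_2(t)e(jz)$.

As $\theta$ preserves the trace and fixes $up$, the left side of \eqref{limit} is unchanged when $\theta$ is applied to four elements of $pR_Tp$. Thus $\langle\omega_2\xi,\Sigma(\omega_2\eta)\rangle=\langle\xi,\Sigma\eta\rangle$ for all $\xi,\eta\in L^2(W)$. This says that $\omega_2$ is symmetric in $s$ and $t$ wherever both $(z,s,t)$ and $(z,t,s)$ lie in $W$.
\end{proof}

For $r\in\T$, put $E_r=E\cap(E-r)$. An \emph{$r$-gauge} is a function $g$ on $\T$ with $|g|=1_{E_r}$ such that
\begin{equation}\label{gauge}
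1_E(z+t)\,\omega(z+r,t)\,g(z)=1_E(z+r)\,\omega(z,t)\,g(z+t)
\end{equation}
for $m\times\sigma$-almost all $(z,t)$. Both sides have modulus one when $z,z+t\in E_r$, and vanish otherwise. By Lemma \ref{lem2.3}, an $r$-gauge is unique up to a scalar. Lemma \ref{lem4.2} says that $\omega(\cdot,s)$ is an $s$-gauge for $\sigma$-almost all $s$. The spectral gap allows us to pass from this Lebesgue null set of translations to all of them.

\begin{lem}\label{lem4.3}
There is an $r$-gauge for every $r\in\T$.
\end{lem}

\begin{proof}
Since $\sigma$ has full support, there are $s_n\to r$ and $s_n$-gauges $g_n$. The function $F=g_n\overline{g_l}$ has modulus $1_Y$, where $Y=E_{s_n}\cap E_{s_l}$ has measure at least $1-3\vp$. When $z,z+t\in Y$, equation \eqref{gauge} gives
\[
|F(z+t)-F(z)|=|\omega(z+s_n,t)-\omega(z+s_l,t)|.
\]
The right side tends to $0$ in $L^2(m\times\sigma)$ as $n,l\to\infty$. The remaining pairs $(z,t)$ contribute at most $6\vp$ to the left side of \eqref{gap}. Hence
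\[
\liminf_{n,l\to\infty}|\langle g_n,g_l\rangle|^2\ge1-3\vp-3\vp/\gamma>\tfrac12.
\]
It follows that a subsequence of $(g_n)$ has a nonzero weak$^*$ limit $g\in L^\infty(\T)$.

Translation is continuous in $L^2$, so $g$ vanishes off $E_r$ and satisfies the linear equation \eqref{gauge}. Taking moduli in that equation and using Lemma \ref{lem2.3}, we see that $|g|$ is constant on $E_r$. A multiple of $g$ is then an $r$-gauge.
\end{proof}

\begin{lem}\label{lem4.4}
There are $w\in\cl U(Np)$ and a unimodular function $\varphi\in L^\infty(\sigma)$ such that $\omega(z,t)=w(z+t)\overline{w(z)}\varphi(t)$ almost everywhere.
\end{lem}

\begin{proof}
Let $g_r$ be the $r$-gauge whose first nonzero Fourier coefficient, in a fixed enumeration of $\Z$, is positive. The pairs $(r,g)$ with $g$ an $r$-gauge form a closed subset of $\T\times L^2(\T)$. So $r\mapsto g_r$ has a Borel graph and is a Borel map, and we may take $g_r(z)$ to be jointly measurable.

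Fix $r,r'$ and put $Y=E_{r'}\cap E_{r+r'}$. Both $g_{r+r'}(z)$ and $g_r(z+r')g_{r'}(z)$ are solutions $h$ of
\[
\omega(z+r+r',t)h(z)=\omega(z,t)h(z+t),\qquad z,z+t\in Y.
\]
By Lemma \ref{lem2.3}, there is $\lambda(r,r')\in S^1$ with
\[
g_{r+r'}(z)=\lambda(r,r')\,g_r(z+r')\,g_{r'}(z)\quad\text{for almost all }z\in Y.
\]
Any four translates of $E$ meet in a set of positive measure, so $\lambda$ is a Borel $2$-cocycle on $\T$. Every $S^1$-valued Borel $2$-cocycle on the circle is the coboundary of a Borel function. Indeed, the associated central extension \cite[Chapter VII]{Varadarajan} is a compact connected two-dimensional Lie group, hence a torus, and so it splits. After multiplying each $g_r$ by a scalar we may assume that $\lambda=1$.

The function $G(z,z')=g_{z'-z}(z)$ now satisfies $G(z,z'')=G(z',z'')G(z,z')$ for Lebesgue almost all triples in $E^3$. Fix a suitable $z''$ and put $w(z)=\overline{G(z,z'')}$. Then $g_r(z)=w(z+r)\overline{w(z)}$ for almost all $(r,z)$. Substituting this in \eqref{gauge} shows that
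\[
\omega'(z,t)=\omega(z,t)\overline{w(z+t)}w(z)
\]
satisfies $\omega'(z+r,t)=\omega'(z,t)$ for $m\times m\times\sigma$-almost all $(r,z,t)$ with $z,z+r\in E_t$. Thus, for $\sigma$-almost all $t$, the function $\omega'(\cdot,t)$ equals a constant $\varphi(t)$ on $E_t$.
\end{proof}

\begin{thm}\label{thm4.5}
Let $T$ be Chacon's transformation, let $E$ be admissible, and put $p=1_E$. Then $N_Tp$ is an ultrasingular masa in $pR_Tp\cong R$. Admissible sets of different measures give nonisomorphic inclusions.
\end{thm}

\begin{proof}
The last statement is contained in Proposition \ref{pro3.3}. Let $\theta\in\Aut(pR_Tp,Np)$. By Lemma \ref{lem4.4}, after composing with some $\Ad w^*$ we may assume that its multiplier is $\varphi(t)$.

Let $V_0$ be the unitary on $L^2(X)$ which fixes $1$ and acts on $L^2_0(X)=L^2(\sigma)$ as multiplication by $\varphi$. Put $V=V_0\otimes1$ on $L^2(R_T)=L^2(X)\otimes L^2(\T)$. Then $V$ is an $N$-bimodule map which agrees with $\theta$ on $pR_Tp$. It also commutes with the dual action, which is translation in $L^2(\T)$. Therefore $V$ restricts to an automorphism of $qR_Tq$ for every translate $q$ of $p$.

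Since $m(E)>2/3$, any three points of $\T$ lie in a common translate of the open set $E$. By compactness of $\T^3$, there is a finite partition of $\T$ into arcs, with indicator functions $q_i$, such that any three of the arcs lie in a common translate of $E$. So $V$ maps each $q_iR_Tq_j$ onto itself and preserves adjoints, and for $x,y\in R_T$,
\[
V(xy)=\sum_{i,j,k}V(q_ixq_j\,q_jyq_k)=\sum_{i,j,k}V(q_ixq_j)V(q_jyq_k)=V(x)V(y).
\]
Thus $V$ is an automorphism of $R_T$. It fixes $u$ and preserves $L^\infty(X)$, so it induces a measure preserving transformation commuting with $T$. By Proposition \ref{Chacon} (iii), $V=\Ad u^k$ for some $k$. Hence $\theta=\Ad(u^kp)$.
\end{proof}

\section{Masas in arbitrary factors}\label{sec5}

In this section we transfer Theorem \ref{thm4.5} to a hyperfinite subalgebra $B$ of a general \IIi factor. Replacing $u$ by $cu$, for a unitary $c\in L^\infty(X)$, does not change the isomorphism class of $N_T\subseteq R_T$. The next lemma shows that a random choice of $c$ makes everything outside $B$ absolutely continuous.

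\begin{lem}\label{lem5.1}
Let $D=L^\infty(X,\mu)$ be a masa in a \IIi factor $M$, and let $u\in M$ be a unitary normalizing $D$ and implementing an aperiodic transformation $T$. Put $B=(D\cup\{u\})''$. Then there is $c\in\cl U(D)$ such that, for $v=cu$, the joint spectral measure of left and right multiplication by $v$ on $L^2(M)\ominus L^2(B)$ is absolutely continuous with respect to $m\times m$.
\end{lem}

\begin{proof}
Let $(\xi_n)$ be a dense sequence in $L^2(M)\ominus L^2(B)$, and let $P$ be the projection valued measure on $X\times X$ defined by $D$. For $j,l\in\Z$, define complex measures
\[
\kappa_{n,j,l}=\langle P(\cdot)(u^j\xi_nu^{-l}),\xi_n\rangle.
\]
Each is absolutely continuous with respect to $\mu_{\xi_n}$. As $D$ is a masa, the values of $P$ on the graphs of the powers of $T$ are the projections onto the spaces $u^iL^2(D)\subseteq L^2(B)$. These graphs are therefore $\mu_{\xi_n}$-null. Moreover, the marginals of $\mu_{\xi_n}$ are nonatomic. It follows that $|\kappa_{n,j,l}|\times|\kappa_{n,j,l}|$-almost every quadruple $(x,y,x',y')$ consists of points in four distinct infinite orbits.

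For $k\ge1$, let $Y_k\subseteq X$ be maximal, modulo null sets, among the sets whose translates $T^iY_k$, $0\le i<2^{k-1}$, are disjoint. Then $\mu(Y_k)\le2^{1-k}$. By maximality and aperiodicity, almost every orbit segment of length $2^k$ meets $Y_k$. After removing an invariant null set, we may assume that every such segment meets $Y_k$, and that each point lies in only finitely many $Y_k$.

Given a finite partition $\cl Q$ of $X$, let $Z_k(\cl Q)$ be the set of quadruples for which two members of the list
\[
T^ix,\ T^iy,\ T^ix',\ T^iy',\qquad|i|\le2^{k+1},
\]
lie in the same cell. Along a refining sequence of partitions which separates points, these sets decrease to a set that is null for all the product measures above. Put $I_k=\{(j,l):2^k\le\max(|j|,|l|)<2^{k+1}\}$, and choose finite partitions $\cl Q_k$ so fine that
\begin{equation}\label{fine}
\sum_{n\le k}\ \sum_{(j,l)\in I_k}\big(|\kappa_{n,j,l}|\times|\kappa_{n,j,l}|\big)\big(Z_k(\cl Q_k)\big)\le2^{-k}.
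\end{equation}

Take independent uniformly distributed random variables $\zeta_{k,Q}\in S^1$, for $k\ge1$ and $Q\in\cl Q_k$, and set
\[
c(x)=\prod_{k\,:\,x\in Y_k}\zeta_{k,\cl Q_k(x)},
\]
where $\cl Q_k(x)$ is the cell containing $x$. Then $v^j=c_ju^j$, where $c_j(x)$ is the product of the values of $c$, or of $\overline c$, along an orbit segment of length $|j|$ contained in $\{T^ix:|i|\le|j|\}$. We have
\[
\langle v^j\xi_nv^{-l},\xi_n\rangle=\int c_j(x)\overline{c_l(y)}\,d\kappa_{n,j,l}(x,y).
\]

Suppose that $(j,l)\in I_k$ and $(x,y,x',y')\notin Z_k(\cl Q_k)$. One of the segments defining $c_j(x)$ and $c_l(y)$ contains a point of $Y_k$. The variable $\zeta_{k,Q}$ attached to this point occurs exactly once, with exponent $\pm1$, in the product $c_j(x)\overline{c_l(y)}\,\overline{c_j(x')}c_l(y')$. So this product has mean zero. By \eqref{fine}, the random variable
\[
\sum_{(j,l)\in I_k}|\langle v^j\xi_nv^{-l},\xi_n\rangle|^2
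\]
has mean at most $2^{-k}$ whenever $k\ge n$. Hence, almost surely, the joint spectral measure of every $\xi_n$ has square summable Fourier coefficients and so is absolutely continuous. The vectors with absolutely continuous spectral measure form a closed subspace, which proves the lemma.
\end{proof}

We allow $B$ to have a center in the next theorem, since this is needed for tensor products.

\begin{thm}\label{thm5.2}
Let $M$ be a \IIi factor, and let $B=\bigoplus_iB_i$ be a unital subalgebra with $B'\cap M\subseteq B$. Suppose that each $B_i$ is a hyperfinite \IIi factor and that the units of the $B_i$ have distinct traces. Then there is a masa $A$ of $M$, contained in $B$, such that
\begin{equation}\label{autA}
\Aut(M,A)=\{\Ad w\circ\theta_0:\ w\in\cl U(A),\ \theta_0\in\Aut(M|B)\}.
\end{equation}
There is a continuum of such masas, no two of which are conjugate by an automorphism of $M$.
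\end{thm}

\begin{proof}
Let $T$ be Chacon's transformation and fix an admissible set $E$. Choose a projection $q\in B$ with center-valued trace $m(E)^{-1}-1$. Let $\widetilde B\subseteq\widetilde M$ be the compression of $\mathbb M_2(B)\subseteq\mathbb M_2(M)$ by $1\oplus q$. The original inclusion is recovered, up to isomorphism, by compressing by any projection of $\widetilde B$ with center-valued trace $m(E)$.

Each summand of $\widetilde B$ is irreducible in the corresponding corner of $\widetilde M$. By Proposition \ref{Facts} (iii), we can identify it with $R_T$ so that its copy $D_i$ of $L^\infty(X)$ is a masa in that corner. Let $u_i$ be its implementing unitary. Then $\bigoplus D_i$ is a masa in $\widetilde M$, and Lemma \ref{lem5.1}, applied to $\bigoplus u_i$, gives a unitary $v=\bigoplus c_iu_i$. There is an automorphism of the $i$th summand fixing $D_i$ and sending $u_i$ to $c_iu_i$. After changing the identifications, we may therefore assume that $v=\bigoplus u_i$. Now all vectors in $L^2(\widetilde M)\ominus L^2(\widetilde B)$ are absolutely continuous over $\bigoplus_iN_T$, while all vectors in $L^2(\widetilde B)$ are singular by the remark following \eqref{W}.

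Compress by $\bigoplus_i1_E$. This produces an abelian algebra $A=\bigoplus A_i\subseteq B$ such that each $A_i\subseteq B_i$ is isomorphic to the inclusion of Theorem \ref{thm4.5}, and $L^2(B)$ is exactly the space of singular vectors in $L^2(M)$ over $A$. The vectors of $L^2(A'\cap M)$ are singular, so $A'\cap M=A'\cap B=A$.

If $\theta\in\Aut(M,A)$, then $\theta$ preserves the space of singular vectors, so $\theta(B)=B$. Since the units of the $B_i$ have distinct traces, $\theta$ preserves each $B_i$ and each $A_i$. Theorem \ref{thm4.5} gives $w_i\in\cl U(A_i)$ with $\theta|_{B_i}=\Ad w_i$. For $w=\sum w_i$, the automorphism $\Ad w^*\circ\theta$ fixes $B$ pointwise. The reverse containment in \eqref{autA} is clear.

Finally, the same argument shows that an automorphism carrying the masa built from $E$ onto that built from $E'$ preserves each $B_i$. By Theorem \ref{thm4.5}, this forces $m(E)=m(E')$.
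\end{proof}

\begin{cor}\label{cor5.3}
Every irreducible hyperfinite subfactor $B$ of a \IIi factor $M$ contains a singular masa $A$ of $M$ with $\Aut(M,A)=\{\Ad w:w\in\cl U(A)\}\times\Aut(M|B)$. In particular, every \IIi factor with separable predual has a masa $A$ with $\Aut(M,A)=\Aut(M|A)$.
\end{cor}

\begin{proof}
Take $A$ from Theorem \ref{thm5.2}. The two subgroups commute because $A\subseteq B$. Irreducibility means that $\Aut(M|B)$ contains no nontrivial inner automorphism, so the product is direct and $A$ is singular. The last statement follows from Proposition \ref{Facts} (ii).
\end{proof}

\section{Ultrasingular masas in tensor products}\label{sec6}

To obtain an ultrasingular masa from Theorem \ref{thm5.2}, we must choose $B$ so that no outer automorphism fixes it pointwise. Say that $\theta\in\Aut(M)$ is \emph{inner on} a subalgebra $B$ if $\theta|_B=\Ad v|_B$ for some $v\in\cl U(M)$.

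\begin{lem}\label{lem6.1}
Let $(B_i)$ be a finite or countable family of irreducible hyperfinite subfactors of a \IIi factor $M$. Suppose that every automorphism of $M$ which is inner on each $B_i$ is inner. Then $M$ contains a continuum of pairwise nonconjugate ultrasingular masas.
\end{lem}

\begin{proof}
Choose nonzero projections $p_i\in B_i$ whose traces are distinct and sum to $1$, and unitaries $y_i\in M$ such that the projections $y_ip_iy_i^*$ are orthogonal. Then $B=\bigoplus y_ip_iB_ip_iy_i^*$ satisfies the hypotheses of Theorem \ref{thm5.2}.

Let $\theta\in\Aut(M|B)$ and fix $i$. On $p_iB_ip_i$ we have $\theta=\Ad y$, where $y=\theta(y_i)^*y_i$. Choose a finite system of matrix units $(f_{kl})$ in $B_i$ with $\sum f_{kk}=1$ and $f_{11}\le p_i$. The element $v=\sum_k\theta(f_{k1})yf_{1k}$ satisfies $vbv^*=\theta(b)$ for all $b\in B_i$, and in particular it is unitary. So $\theta$ is inner on each $B_i$, and is therefore inner. Its implementing unitary lies in $B'\cap M=Z(B)$, which is contained in every masa of $B$. By \eqref{autA}, the masas of Theorem \ref{thm5.2} are ultrasingular.
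\end{proof}

The next lemma is a form of Kakutani's random ergodic theorem \cite{Kakutani}. Give $j\in\mathbb N=\{1,2,\dots\}$ the weight $2^{-j}$, let $Y=\mathbb N^{\Z}$ carry the product measure, and let $(Sy)_n=y_{n+1}$ be the shift.

\begin{lem}\label{lem6.2}
Let $(V_j)_{j\ge1}$ be unitaries on a separable Hilbert space $H$. If $F\in L^2(Y,H)$ satisfies $F(Sy)=V_{y_0}F(y)$ almost everywhere, then $F$ is constant and its value is fixed by every $V_j$.
\end{lem}

\begin{proof}
The component of $F$ in the space of common fixed vectors is $S$-invariant, and so constant. We may therefore assume that there are no nonzero common fixed vectors, and must show that $F=0$. By strict convexity, the contraction $\Pi=\sum2^{-j}V_j$ has no nonzero fixed vector, so the Ces\`aro means of its powers tend strongly to $0$.

For $F'\in L^2(Y,H)$, put
\[
J_n(F')=\int\langle V_{y_{n-1}}\cdots V_{y_0}F'(y),F'(S^ny)\rangle\,dy.
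\]
If $F'$ depends only on $y_{-k},\dots,y_k$, then independence gives $J_n(F')=\langle\Pi^{n-2k-1}\xi,\eta\rangle$ for $n>2k$, with vectors $\xi,\eta$ not depending on $n$. So the Ces\`aro means of $J_n(F')$ tend to $0$. By approximation the same is true for $F$. But $J_n(F)=\|F\|_2^2$ for all $n$.
\end{proof}

\begin{thm}\label{thm6.3}
Let $M_1$ and $M_2$ be \IIi factors with separable preduals. Then $M=M_1\vnotimes M_2$ contains a continuum of pairwise nonconjugate ultrasingular masas.
\end{thm}

\begin{proof}
Choose irreducible hyperfinite subfactors $R_i\subseteq M_i$. By Tomita's commutation theorem, $B_0=R_1\vnotimes R_2$ is irreducible in $M$.

Using Proposition \ref{Facts} (iii), write $R_1=L^\infty(Y)\rtimes_S\Z$, where $D=L^\infty(Y)$ is a masa in $M_1$, and let $u$ be the implementing unitary. Let $(w_j)$ be a $\|\cdot\|_2$-dense sequence in $\cl U(M_2)$. Define $c\in D\vnotimes M_2$ by $c(y)=w_{y_0}$, and put $v=(u\otimes1)c$. This unitary implements $S$ on $D\otimes1$, and its nonzero powers are orthogonal to $D\otimes1$. So $B_1=((D\otimes1)\cup\{v\})''$ is isomorphic to $R_S$, and is a hyperfinite \IIi factor.

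Consider $\theta=\alpha\otimes\beta$, with $\alpha\in\Aut(M_1|R_1)$ and $\beta\in\Aut(M_2)$, and suppose that $F\in M$ satisfies
\begin{equation}\label{inter}
\theta(b)F=Fb,\qquad b\in B_1.
\end{equation}
Then $F\in(D\otimes1)'\cap M=D\vnotimes M_2$, and taking $b=v$ gives
\[
F(Sy)=\beta(w_{y_0})F(y)w_{y_0}^*.
\]
Apply Lemma \ref{lem6.2} on $L^2(M_2)$, with $V_j\xi=\beta(w_j)\xi w_j^*$. It shows that $F=1\otimes F_0$, where $\beta(x)F_0=F_0x$ for all $x\in M_2$. The case $\theta=\id$ proves that $B_1$ is irreducible. The case where $F$ is unitary proves that $\beta$ is inner whenever $\theta$ is inner on $B_1$.

Construct $B_2$ in the same way, with the roles of $M_1$ and $M_2$ exchanged. Suppose that $\theta\in\Aut(M)$ is inner on $B_0$, $B_1$ and $B_2$. After an inner perturbation, it fixes $B_0$ pointwise. It then preserves $(1\otimes R_2)'\cap M=M_1\otimes1$ and $(R_1\otimes1)'\cap M=1\otimes M_2$. So $\theta=\alpha\otimes\beta$, with $\alpha\in\Aut(M_1|R_1)$ and $\beta\in\Aut(M_2|R_2)$. By the previous paragraph, both $\alpha$ and $\beta$ are inner. Lemma \ref{lem6.1} completes the proof.
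\end{proof}

Lemma \ref{lem6.1} applies to other factors as well.

\begin{cor}
For every outer action of a countable group $G$ on $R$, the factor $R\rtimes G$ contains an ultrasingular masa.
\end{cor}

\begin{proof}
The subfactors $R\rtimes\langle g\rangle$, $g\in G$, are irreducible and injective, and so hyperfinite by \cite{Connes}. If $\theta$ is inner on each of them, we may assume that it fixes $R$ pointwise. Each implementing unitary then commutes with $R$ and is a scalar, so $\theta=\id$.
\end{proof}

\section{The masa of a generic transformation}\label{sec7}

The results of Section \ref{sec3} recover the unitary $u$ from the masa $N_T$, up to a scalar and inversion. To prove Theorem \ref{Generic}, it remains to recover $T$ from $u$. The argument of Section \ref{sec4} is not available, since the generic transformation has no spectral gap. The following lemma replaces it, and needs only ergodicity.

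\begin{lem}\label{lem7.1}
Let $T$ be an ergodic transformation of a nonatomic probability space $(X,\mu)$. Let $D_1\subseteq R_T$ be an abelian von Neumann subalgebra which is normalized by $u$ and generates $R_T$ together with $u$. If the transformation $S$ induced by $u$ on $D_1$ is ergodic, then $S$ is conjugate to $T$.
\end{lem}

\begin{proof}
Write $D=L^\infty(X)$. Represent $R_T$ in $D\vnotimes\mathbb B(\ell^2\Z)$ by sending $a\in D$ to the function $x\mapsto\operatorname{diag}(a(T^nx))_{n\in\Z}$ and $u$ to $1\otimes\lambda$, where $\lambda$ is the bilateral shift. Then
\begin{equation}\label{cov}
(ubu^*)(x)=\lambda b(x)\lambda^*=b(T^{-1}x),\qquad b\in R_T.
\end{equation}
For $b,b'\in D_1$, it follows that $b(x)$ commutes with $b'(T^nx)$ for all $n$ and almost all $x$. Let $y$ and $y'$ lie in the essential ranges of $b$ and $b'$ for the $*$-strong topology. Given neighborhoods of $y$ and $y'$, ergodicity provides an integer $n$ and a set of $x$ of positive measure for which $b(x)$ and $b'(T^nx)$ lie in these neighborhoods. Hence $yy'=y'y$. The essential ranges of the elements of $D_1$ therefore generate an abelian von Neumann algebra $C=L^\infty(Z)$, and $D_1\subseteq D\vnotimes C$. We fix a probability measure in the measure class of $Z$.

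By \eqref{cov}, $\lambda$ normalizes $C$. If $y\in C$ commutes with $\lambda$, then $1\otimes y$ lies in $N_T$ and commutes with $D_1$, so it is central in $R_T$. Thus $\lambda$ induces an ergodic nonsingular transformation of $Z$.

The slice map $\mu\otimes\id$ is normal and, by \eqref{cov}, $S$-invariant on $D_1$. The ergodic theorem gives $(\mu\otimes\id)(b)=\tau(b)1$ for $b\in D_1$. So $D_1$ and $1\otimes C$ are independent, and they generate an algebra $Q\cong D_1\vnotimes C$ on which $T\times\id$ acts as $S\times\id$.

The subspace $L^2(Q)\subseteq L^2(X)\otimes L^2(Z)$ reduces both $1\otimes C$ and the Koopman unitary of the transformation of $Z$. By ergodicity these generate $1\otimes\mathbb B(L^2(Z))$. Hence the conditional expectation onto $Q$ acts only in the first variable, and $Q=D_0\vnotimes C$ for some subalgebra $D_0\subseteq D$. As $D_1$ and $u$ generate $R_T$, we get $R_T\subseteq D_0\vnotimes\mathbb B(\ell^2\Z)$, which forces $D_0=D$. Therefore $S\times\id_Z$ is conjugate to $T\times\id_Z$, and the uniqueness of the ergodic decomposition gives the result.
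\end{proof}

\begin{thm}\label{thm7.2}
Let $T$ be weakly mixing and satisfy \eqref{W}. Let $S$ be a free ergodic probability measure preserving action of a countable abelian group $G$ on $Y$. If $N_S\subseteq R_S$ is isomorphic to $N_T\subseteq R_T$, then $S$ is conjugate to $T$ under an isomorphism $G\cong\Z$.
\end{thm}

\begin{proof}
Identify the two inclusions. The equality $N_T=N_S$ is given by a measure preserving Borel isomorphism $f\colon\T\to\widehat G$. If $\rho$ is the maximal spectral type of $S$ on $L^2_0(Y)$, then $f\times f$ carries the class of $\nu_\sigma$ to that of $\nu_\rho$. The discussion before Proposition \ref{pro3.3} shows that $\rho$ is nonatomic and that \eqref{paths} holds.

Transport the flip of $\widehat G^3$ to $\T^3$ by $f$. The resulting map preserves the class of $\pi_\sigma$, fixes the endpoints of each path, and moves almost every path. So it takes almost every good path to a different good path with the same endpoints, and hence agrees almost everywhere with the flip of $\T^3$. This is \eqref{par} with $E=\T$.

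By Lemma \ref{lem3.2}, $f=\phi+k$ almost everywhere, and $\phi$ is an isomorphism of compact groups because $f$ is a measure preserving bijection. Thus $G\cong\Z$, and the canonical unitary of one of its generators is a scalar multiple of $u$. Now apply Lemma \ref{lem7.1} to $D_1=L^\infty(Y)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Generic}]
Weak mixing is a $G_\delta$ condition on $T$ \cite{Halmos}. So is \eqref{W}, since it says that $\inf_n d\big(U^n,\frac12(1+U)\big)=0$, where $d$ metrizes the weak operator topology on the unit ball. Both conditions hold on the conjugacy class of Chacon's transformation, and the conjugacy class of any aperiodic transformation is dense \cite{Halmos}. Hence Theorem \ref{thm7.2} applies to a dense $G_\delta$ set.
\end{proof}

\end{document}
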